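\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Sy}{{\mathfrak S}_3}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defn}[prop]{Definition}

\title[Hyperbolic manifolds with a given fundamental group]
{Infinitely many convex cocompact hyperbolic manifolds with the same fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed surface of large genus is homotopy equivalent to infinitely many
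pairwise non-homeomorphic convex cocompact hyperbolic $4$-manifolds. Topological finiteness
also fails in dimension $4$ for a group without cyclic splittings, and it fails in every
higher dimension. The examples are built from cyclic loxodromic groups that converge to a
lattice of translations.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

This paper concerns convex cocompact real hyperbolic $n$-manifolds with a prescribed
fundamental group $G$. Their holonomy representations form an open set
$$
 \CC(G,n)\subset \Hom(G,\Isom(\Hy^n)),
$$
and the topology of the manifold is constant on each connected component of
$\CC(G,n)/\Aut(G)$. Our aim is to answer the following question. \newline\noindent
\textbf{Finiteness problem} Given $G$ and $n$, do the convex cocompact hyperbolic
$n$-manifolds with fundamental group $G$ fall into finitely many homeomorphism types?
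Does $\CC(G,n)/\Aut(G)$ have finitely many connected components?

For $n\leq 3$ the answer is known to be positive. We show that it is negative in all other
dimensions.

\begin{theorem}\label{thm:main}
In each of the following cases, $G$ is the fundamental group of infinitely many pairwise
non-homeomorphic orientable convex cocompact hyperbolic $n$-manifolds:
\begin{enumerate}
 \item\label{main:surface} $n=4$, and $G$ is the fundamental group of a closed orientable
 surface of any sufficiently large genus;
 \item\label{main:rigid} $n=4$, and $G$ is a certain torsion-free hyperbolic group that does
 not split over a trivial or cyclic subgroup;
 \item\label{main:high} $n\geq 5$ is arbitrary, and $G=A*B*\Z$, where $A$ and $B$ are the
 fundamental groups of suitable closed hyperbolic manifolds of dimensions $2$ and $n-2$.
\end{enumerate}
In each case $\CC(G,n)/\Aut(G)$ has infinitely many connected components. Infinitely many of
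them are represented by the terms of one convergent sequence in $\Hom(G,\Isom(\Hy^n))$.
\end{theorem}

In case~\eqref{main:surface} the manifolds are distinguished by the simplicial volume of their
conformal boundary, and in the other two cases by equivariant intersection numbers. We do not
estimate the smallest genus that occurs in case~\eqref{main:surface}, and our method says nothing
about small genus.

We now recall what was known. In dimension $3$, K.~Johannson~\cite{Joh} and
G.~A.~Swarup~\cite{Sw} proved that a homotopy type contains only finitely many Haken manifolds.
R.~Canary and D.~McCullough~\cite{CM} describe the consequences for deformation spaces of
Kleinian groups. In dimension $4$, M.~Gromov, H.~B.~Lawson and W.~Thurston~\cite{GLT},
N.~Kuiper~\cite{Ku} and M.~Kapovich~\cite{Ka1} found convex cocompact structures on non-trivial
plane bundles over surfaces, and~\cite{GLT} also contains surface groups with knotted limit sets.
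These constructions give many topological types as the genus grows. B.~Apanasov and
A.~Tetenov~\cite{AT} obtained non-product cobordisms from knotted configurations of spheres.

For a fixed group, the earlier results point towards finiteness. Kapovich~\cite{Ka2} bounded the
intersection number of two closed incompressible surfaces in a hyperbolic $4$-manifold in terms of
their genera, so only finitely many plane bundles over a given surface are hyperbolic.
I.~Belegradek~\cite{Be1} proved, in every dimension, that only finitely many hyperbolic manifolds
are orientable vector bundles over a given closed negatively curved manifold of dimension at least
$3$. He also proved finiteness up to tangential homotopy equivalence for large classes of
groups~\cite{Be2}. A basic tool in this area is compactness of the space of discrete faithful
representations of a group without elementary splittings, due to J.~Morgan~\cite{Mo}.
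Case~\eqref{main:rigid} shows that this compactness does not imply topological finiteness.
We refer to~\cite{Ka3} for a survey of these deformation spaces. To our knowledge, the finiteness
problem was open for every $n\geq 4$, even for surface groups.

Our method is to study the holonomy when the complex length of one element $c$ tends to zero
tangentially to the imaginary axis. T.~J{\o}rgensen~\cite{Jor} discovered that the cyclic group
$\langle c\rangle$ then approaches a group of translations of rank $2$. In dimension $3$ this
phenomenon was exploited by S.~Kerckhoff and W.~Thurston~\cite{KT} and by J.~Anderson and
R.~Canary~\cite{AC}. In higher dimensions the remaining generators of $G$ have room to knot and link
with their images under the second translation. A fixed finite configuration then produces linking
with the images under an arbitrarily high power of $c$. In dimension $4$ we realize the
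configurations by reflections in chains of spheres, in the tradition of~\cite{GLT} and~\cite{AT}.
Placing such spheres along a cubical grid is a device that also appears in work of M.~Boege,
G.~Hinojosa and A.~Verjovsky~\cite{BHV}.

\section{Basic notions and preparatory results}\label{sec:prep}

\subsection{Convex cocompact representations}\label{ssec:cc}

We use the upper half-space model of $\Hy^n$, with sphere at infinity
$S^{n-1}=\R^{n-1}\cup\{\infty\}$. A discrete group $\Gamma\subset\Isom(\Hy^n)$ with domain of
discontinuity $\Omega\subset S^{n-1}$ is \emph{convex cocompact} if $(\Hy^n\cup\Omega)/\Gamma$ is
compact. For a finitely generated torsion-free group $G$, the set $\CC(G,n)$ consists of the
faithful representations with convex cocompact image. Equivalently, it consists of the
representations whose orbit maps are quasi-isometric embeddings. It is open, and the homeomorphism
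type of $\Hy^n/\rho(G)$ is a locally constant function of $\rho\in\CC(G,n)$,
see~\cite{CEG} and~\cite{Bo2}.

\subsection{Reflection groups}\label{ssec:refl}

A closed ball in $\R^3$ with center $p$ and radius $r$ corresponds to a unit spacelike vector
$b\in\R^{4,1}$. In suitable linear co-ordinates $b=r^{-1}(1,p,|p|^2-r^2)$, and
$$
 \langle b,b'\rangle=\frac{r^2+r'^2-|p-p'|^2}{2rr'}.
$$
We call two balls \emph{adjacent} if $\langle b,b'\rangle=-\frac12$, that is, if
\begin{equation}\label{eq:adjacent}
 |p-p'|^2=r^2+r'^2+rr'.
\end{equation}
This means that their common exterior has dihedral angle $\pi/3$.

Let $(B_v)_{v\in V}$ be a family of balls, any two of which are disjoint or adjacent. Let $X$ be
the adjacency graph, and assume that it has no triangles. Set
\begin{equation}\label{eq:W}
 W=\langle\, s_v\ (v\in V) \mid s_v^2=1,\ (s_us_v)^3=1 \mbox{ for adjacent } u,v\,\rangle .
\end{equation}
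Assume that the hemispheres over the balls are locally finite in $\Hy^4$, and let
$P\subset\Hy^4$ be the closed region above all of them. Poincar\'e's theorem for Coxeter
polyhedra~\cite[Chapter~5]{VS} states that the reflections in these hemispheres define a faithful
discrete action of $W$. The polyhedra $wP$ form a locally finite tiling on which $W$ acts simply
transitively, and every $W$-orbit meets $P$ exactly once.

For $U\subset V$ let $W_U$ be the subgroup generated by the $s_v$ with $v\in U$. It is the Coxeter
group of the subgraph induced on $U$, and $W_U\cap W_{U'}=W_{U\cap U'}$. Any three generators
generate one of the groups
\begin{equation}\label{eq:three}
 \Z/2*\Z/2*\Z/2,\qquad \Sy*\Z/2,\qquad \Sy*_{\Z/2}\Sy ,
\end{equation}
where $\Sy$ is the symmetric group. None of these is virtually cyclic. Every finite subgroup of
$W$ is conjugate into some finite $W_U$, so into one where $U$ is a vertex or an edge.

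We will need a description of the faces of $P$. Put $f_v(x)=r_v^2-|x-p_v|^2$ and
$$
 C_v=\{x\in B_v \colon f_v(x)\geq f_u(x) \mbox{ for all } u\in V\}.
$$
The neighbours of $B_v$ are pairwise disjoint. Hence $C_v$ is obtained from $B_v$ by cutting off
disjoint caps, one for each neighbour, and it contains $p_v$ in its interior. Two adjacent cells
$C_u,C_v$ meet in a flat disc, which the segment $[p_u,p_v]\subset C_u\cup C_v$ crosses at its
center. These segments define an embedding of $X$ in $\R^3$, whose image we denote by $|X|$.
We have
\begin{equation}\label{eq:epigraph}
 P=\{(x,y)\in\R^3\times\R_{>0}\colon y\geq f(x)\},\qquad
 f=\sqrt{\max(0,\sup\nolimits_v f_v)},
\end{equation}
and the face of $P$ with label $v$ lies over $C_v$.

\subsection{Hyperbolic links and simplicial volume}\label{ssec:links}

We call a compact $3$-manifold with toral boundary \emph{hyperbolic} if its interior has a complete
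hyperbolic metric of finite volume. We use three classical results.
\begin{itemize}
 \item (R.~Myers~\cite[Theorem~1.1]{My}, combined with Thurston's hyperbolization theorem.)
 Every non-empty link in a compact connected orientable $3$-manifold with toral boundary is
 homotopic to a link with hyperbolic exterior.
 \item (W.~Thurston~\cite[Chapters~5 and~6]{Th}.) Let $E$ be hyperbolic, and let $E_j$ be obtained
 by Dehn filling a fixed non-empty set of boundary tori along slopes that all tend to infinity.
 Then for large $j$ the manifold $E_j$ is hyperbolic and $\vol(E_j)<\vol(E)$. Moreover
 $\vol(E_j)\to\vol(E)$.
 \item (M.~Gromov~\cite{Gr}, T.~Soma~\cite{So}.) Let a closed orientable $3$-manifold $N$ be cut by
 incompressible tori into hyperbolic and Seifert fibered pieces. Then its simplicial volume
 $\Vert N\Vert$, which is a homotopy invariant, is the total volume of the hyperbolic pieces divided
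 by the volume $v_3$ of the regular ideal tetrahedron.
\end{itemize}

\begin{prop}\label{prop:ends}
If two compact manifolds with connected boundaries $N,N'$ have homeomorphic interiors, then $N$ and
$N'$ are homotopy equivalent.
\end{prop}

\begin{proof}
Identify the interiors. Choose neighbourhoods of the end
$U_1\supset U_1'\supset U_2\supset U_2'$, where $U_1,U_2$ come from one collar of $N$ and
$U_1',U_2'$ from one collar of $N'$. The inclusions $U_2\to U_1$ and $U_2'\to U_1'$ are homotopy
equivalences. So $U_2\to U_1'$ has both a left and a right homotopy inverse.
\end{proof}

\subsection{Equivariant intersection numbers}\label{ssec:int}

Let $M$ be an oriented aspherical smooth $n$-manifold with an identification $\pi_1(M)\cong G$.
Let $A,B\subset G$ be the fundamental groups of closed oriented aspherical manifolds $F_A,F_B$ of
complementary dimensions. Choose transverse maps $F_A,F_B\to M$ that induce the inclusions, with
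equivariant lifts $a\colon\tilde F_A\to\tilde M$ and $b\colon\tilde F_B\to\tilde M$. The finitely
many intersection points in $M$ correspond to the $A\times B$-orbits of triples $(x,\gamma,y)$ with
$\gamma\in G$ and $a(x)=\gamma b(y)$. Counting them with signs, separately for each double coset
$A\gamma B$, we get a function
$$
 I_M\colon A\backslash G/B\to\Z
$$
with finite support. The double coset is constant along each component of the intersection locus of
two transverse homotopies. Hence $I_M$ does not depend on the chosen maps.

If $A\cap\gamma B\gamma^{-1}$ is trivial, then $I_M(\gamma)$ is the total intersection number of
$a$ and $\gamma b$ in $\tilde M$. Local intersection numbers are homological invariants, so
homeomorphisms preserve $I_M$ up to a global sign, once the fundamental groups are identified
accordingly.

\section{Asymptotic behaviour of short loxodromic elements}\label{sec:lox}

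We write $\R^{n-1}=\C\times\R^{n-3}$, and let $\Lambda=\Z+\Z\ii$ act by translations on the first
factor. Its generators are denoted by
$$
 c(z,h)=(z+1,h),\qquad t(z,h)=(z+\ii,h).
$$
For an integer $j\geq1$ and $w\in\C$ we set
\begin{equation}\label{eq:flow}
 L_j=\frac{2\pi\ii}{j-\ii},\qquad
 \Phi_j^w(z,h)=\left(e^{L_jw}z+\frac{e^{L_jw}-1}{L_j},\ |e^{L_jw}|\,h\right).
\end{equation}
The map $w\mapsto\Phi_j^w$ is a homomorphism from $\C$ to the group of orientation preserving
similarities that fix $x_j=(-1/L_j,0)$. Its kernel is generated by $j-\ii$. We define
$$
 c_j=\Phi_j^1 .
$$
This element is loxodromic, because $\Re L_j\neq0$. As $j\to\infty$, the map $\Phi_j^w$ tends to
translation by $w$. Therefore
\begin{equation}\label{eq:limits}
 c_j\to c,\qquad c_j^{\,j}=\Phi_j^{\ii}\to t .
\end{equation}
This is the example of~\cite{Jor}. It is convenient to straighten the action by the map
$$
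 F_j\colon\C\times\R^{n-3}\to\R^{n-1},\qquad F_j(w,h)=\Phi_j^w(0,h).
$$
It has the following properties, all immediate from~\eqref{eq:flow}:
\begin{itemize}
 \item $F_j$ is the universal covering of $\{z\neq-1/L_j\}$, with deck group generated by
 translation by $j-\ii$;
 \item $F_j\circ c=c_j\circ F_j$;
 \item $F_j$ converges to the identity, smoothly on compact sets.
\end{itemize}

\begin{prop}\label{prop:return}
Let $K_j\to K$ and $K_j'\to K'$ be sequences of compact subsets of $\R^{n-1}$ that converge in the
Hausdorff metric, and let $k_j\in\Z$. Assume that the Euclidean distance between $K_j$ and
$c_j^{k_j}K_j'$ tends to $0$. Then there exist $m,l\in\Z$ such that
$$
 K\cap c^mt^lK'\neq\varnothing,
$$
and $k_j=m+lj$ along a subsequence.
\end{prop}

\begin{proof}
Pass to a subsequence and pick $y_j\in K_j'$ with $y_j\to y\in K'$ and
$c_j^{k_j}y_j\to x\in K$. Since $F_j$ tends to the identity, there are $\tilde y_j\to y$ and
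$\tilde x_j\to x$ with $F_j(\tilde y_j)=y_j$ and $F_j(\tilde x_j)=c_j^{k_j}y_j$. Then
$$
 \tilde x_j-\tilde y_j=k_j-l_j(j-\ii)\in\Lambda
$$
for some $l_j\in\Z$. A convergent sequence in $\Lambda$ is eventually constant, say equal to
$m+l\ii$. This gives both assertions.
\end{proof}

Now let $n=4$. Set $T=\C/\Lambda$ and
$$
 Y_j=(\R^3\setminus\{x_j\})/\langle c_j\rangle\cong S^2\times S^1 .
$$

\begin{prop}\label{prop:filling}
For every $R>0$, the map $F_j$ induces an embedding of $T\times[-R,R]$ into $Y_j$. It exhibits
$Y_j$ as the Dehn filling of both boundary tori along the slope
$j-\ii\in\Lambda=H_1(T,\Z)$.
\end{prop}

\begin{proof}
The elements $1$ and $j-\ii$ generate $\Lambda$, which gives the embedding. Its complement is the
quotient of the two solid cones $\pm h>R\,|L_jz+1|$. Each cone projects to a solid torus, and its
horizontal cross-sections project to meridian discs. The boundary of such a disc is the image under
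$F_j$ of the segment $[0,j-\ii]\times\{\pm R\}$.
\end{proof}

\section{Periodic configurations of balls}\label{sec:conf}

\subsection{Deformation of the period}

\begin{defn}\label{def:conf}
A \emph{periodic configuration} is a $c$-invariant family of closed balls $(B_v)_{v\in V}$ in
$\R^3$, consisting of finitely many $\langle c\rangle$-orbits, with the following properties.
\begin{enumerate}
 \item\label{C1} Any two balls are disjoint or adjacent, and the adjacency graph $X$ has no
 triangles.
 \item\label{C2} We have $B_u\cap t^lB_v=\varnothing$ for all $u,v\in V$ and all $l\neq0$.
 \item\label{C3} There are a function $\nu\colon V\to\Z$ with $\nu(cv)=\nu(v)+1$, and a
 $c$-invariant set of pairwise non-adjacent vertices, called \emph{hinges}, such that every edge on
 which $\nu$ is not constant contains a hinge. For each hinge, the vectors in $\R^{4,1}$ of the
 hinge and of its neighbours are linearly independent.
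 \item\label{C4} There is a $c$-invariant colouring of $V$ by the three transpositions of $\Sy$,
 in which adjacent vertices have different colours.
\end{enumerate}
\end{defn}

Given a periodic configuration, we define $W$ by~\eqref{eq:W} and set
$$
 \Gamma=W\rtimes\langle c\rangle,\qquad cs_vc^{-1}=s_{cv}.
$$
Let $\varphi\colon\Gamma\to\Z$ be the homomorphism with $\varphi(W)=0$ and $\varphi(c)=1$.
The colouring defines a homomorphism $\Gamma\to\Sy$ that is trivial on $c$. We let
\begin{equation}\label{eq:G}
 G=\ker(\Gamma\to\Sy).
\end{equation}
Every element of finite order in $\Gamma$ lies in $W$, and the finite subgroups of $W$ inject into
$\Sy$. So $G$ is torsion-free.

\begin{prop}\label{prop:deform}
For all large $j$ there are balls $B_v^j$, $v\in V$, such that $B^j_{cv}=c_jB_v^j$, and
$B_v^j\to B_v$ for each $v$. For $u\neq v$, the balls $B_u^j$ and $B_v^j$ are adjacent if $u,v$ are
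adjacent in $X$, and are disjoint otherwise.
\end{prop}

\begin{proof}
If $v$ is not a hinge, put
$$
 B_v^j=c_j^{\nu(v)}c^{-\nu(v)}B_v .
$$
This is equivariant and converges to $B_v$. Two adjacent vertices that are not hinges have the same
value of $\nu$. They are moved by the same similarity, so they stay adjacent.

Choose one hinge $z$ in each orbit. The vectors $b_u^j$ of its neighbours are already defined.
Consider the equations
$$
 \langle b,b\rangle=1,\qquad \langle b,b_u^j\rangle=-\tfrac12\quad(u\mbox{ adjacent to }z)
$$
for $b\in\R^{4,1}$. In the limit $j\to\infty$ they are solved by $b_z$, and by
condition~\eqref{C3} their differential at $b_z$ is surjective. The implicit function theorem gives
solutions $b_z^j\to b_z$. We extend this choice to the orbit of $z$ by equivariance. All edges of
$X$ are now realized by adjacent balls.

Suppose that the disjointness assertion fails for infinitely many $j$. Then there are fixed
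$u,v\in V$ and integers $k_j$ such that, along a subsequence, $B_u^j$ meets $c_j^{k_j}B_v^j$
although $u$ and $c^{k_j}v$ are neither equal nor adjacent. By Proposition~\ref{prop:return} we may
assume that $k_j=m+lj$, where $B_u$ meets $t^lB_{c^mv}$. Condition~\eqref{C2} forces $l=0$.
So $k_j=m$, and $B_u$ meets $B_{c^{k_j}v}$. This contradicts condition~\eqref{C1}.
\end{proof}

\subsection{The associated Kleinian groups}

We define $\rho_j\colon\Gamma\to\Isom(\Hy^4)$ by sending $s_v$ to the reflection in
$\partial B_v^j$ and $c$ to $c_j$. The representations $\rho_j$ converge as $j\to\infty$. The sign
of the image in $\Sy$ is the orientation character, so $\rho_j(G)$ preserves orientation.
We introduce
$$
 D_j=\R^3\setminus\Bigl(\{x_j\}\cup\bigcup_{v\in V}\operatorname{int}B_v^j\Bigr),
 \qquad E_j=D_j/\langle c_j\rangle\subset Y_j .
$$
The images in $E_j$ of the sets $D_j\cap\partial B_v^j$ will be called \emph{mirrors}. Each mirror
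inherits a colour.

\begin{prop}\label{prop:cc}
For large $j$ the representation $\rho_j$ is faithful, with convex cocompact image. If $X$ has at
least one edge, then the conformal boundary $N_j$ of
$$
 M_j=\Hy^4/\rho_j(G)
$$
is obtained from $\Sy\times E_j$ by identifying $(\sigma,x)$ with $(\sigma\tau,x)$ whenever $x$ lies
on a mirror of colour $\tau$.
\end{prop}

\begin{proof}
For large $j$ no ball $B_v^j$ contains $x_j$, because there are finitely many orbits and
$x_j\to\infty$. The group $\langle c_j\rangle$ acts properly and cocompactly on
$(\Hy^4\cup S^3)\setminus\{x_j,\infty\}$, so the closed half-balls over the $B_v^j$ are locally
finite in this set. Hence Section~\ref{ssec:refl} applies to the polyhedron $P_j$ above them.
The element $c_j$ preserves $P_j$. It follows that $\Gamma$ preserves the tiling by the polyhedra
$wP_j$, and that the stabilizer of $P_j$ is $\langle c\rangle$. Thus $\rho_j$ is faithful and
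discrete, and each $\Gamma$-orbit in $\Hy^4$ meets $P_j$ in one $\langle c_j\rangle$-orbit.

A point $x\in D_j$ lies on at most two of the spheres. The reflections in these spheres generate a
finite group $W_x$, and the $W_x$-images of $P_j\cup D_j$ cover a neighbourhood of $x$ in
$\Hy^4\cup S^3$. So $\Gamma$-orbits in $\Hy^4$ do not accumulate at $x$, and $D_j$ lies in the
domain of discontinuity $\Omega_j$.

The space $(P_j\cup D_j)/\langle c_j\rangle$ is compact. Its image in the Hausdorff space
$(\Hy^4\cup\Omega_j)/\Gamma$ contains the dense subset $\Hy^4/\Gamma$, so this image is everything.
This proves convex cocompactness. It also shows that the sets $wD_j$, $w\in W$, cover $\Omega_j$.
By the local description above, $wx=w'x'$ holds for $x,x'\in D_j$ exactly when $x=x'$ and
$w^{-1}w'\in W_x$. Dividing by $G=(G\cap W)\rtimes\langle c\rangle$ gives the last assertion.
\end{proof}

\subsection{Configurations on a cubical grid}\label{ssec:grid}

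Consider the cubical grid in $\R^3$ of mesh $1/q$, where $q$ is a positive integer. It is invariant
under $\Lambda$. Around each grid point place the ball of radius $1/(q\sqrt3)$, which we call a
\emph{standard ball}. By~\eqref{eq:adjacent}, standard balls at neighbouring grid points are
adjacent. Any other two are disjoint, since $\sqrt2>2/\sqrt3$. So every family of standard balls
satisfies condition~\eqref{C1}.

Every finite tame graph in $T\times\R$ with vertices of valence at most $3$ is isotopic to a
subgraph of the image of a sufficiently fine grid. Suppose that we then refine the grid by an
integer factor $k\geq2$. Two neighbouring points of the refined grid that both lie on the graph are
then joined by an edge of the refined graph. Indeed, one of them is interior to an old edge in the
direction that joins them, and this edge contains the other.

\section{Topology of the quotients in dimension four}\label{sec:four}

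\subsection{Necklaces}

By Myers' theorem there is a link $K=K_1\cup K_2$ in the interior of $T\times[-1,1]$ with
hyperbolic exterior $E$, both of whose components have the homotopy class $1\in\Lambda$.
We isotope $K$ into a grid, where it has $e\geq 6$ edges with at least three on each component.

\begin{prop}\label{prop:necklace}
For every integer $m\geq2e$ there is a periodic configuration with $m$ orbits of balls, such that
$X$ consists of two $c$-invariant bi-infinite paths and $|X|/\langle c\rangle$ projects
homeomorphically onto $K$.
\end{prop}

\begin{proof}
Write $m=ke+m'$ with $k\geq2$ and $0\leq m'<e$, and refine the grid by the factor $k$. Choose one
component of the preimage in $\R^3$ of each of $K_1,K_2$. The stabilizer in $\Lambda$ of either
component is $\langle c\rangle$. Place standard balls at all grid points on these two lines.
By Section~\ref{ssec:grid}, conditions~\eqref{C1} and~\eqref{C2} hold and the adjacency graph
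consists of the two lines. There are $ke$ orbits.

Next we increase the number of orbits by $m'$. Use the refined mesh as the unit of length, and let
$r=1/\sqrt3$. Consider three consecutive balls with collinear centers at $-1,0,1$. Replace the
middle one by two balls of radius $s$ with centers at $\pm a$ on the same line, where
$$
 s=2\sqrt6-\frac8{\sqrt3}=0.280\ldots,\qquad a=\frac{\sqrt3}2s=0.242\ldots
$$
We have $(2a)^2=3s^2$ and $(1-a)^2=r^2+s^2+rs$, so consecutive balls are again adjacent. Since
$1+a>r+s$, each new ball misses the farther of the two old neighbours. Since $a+s<r$, the new balls
lie inside the removed one, so no other intersection is created. We perform this replacement
$c$-equivariantly, at one interior point of each of $m'$ different edges of the unrefined link.
It does not change $|X|$.

On each line declare one orbit of vertices to be the hinges, and let $\nu$ jump only on the edge
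that follows a hinge. The Gram matrix of a hinge and its two neighbours has determinant
$\frac12-\frac\kappa2-\kappa^2$, where $-\kappa<-1$ is the inner product of the two neighbours.
This is non-zero, so condition~\eqref{C3} holds. Finally, $X/\langle c\rangle$ consists of two
cycles of length at least $3$, so it has a proper colouring with three colours.
\end{proof}

\begin{prop}\label{prop:surface}
For the configuration of Proposition~\ref{prop:necklace}, the group $G$ is the fundamental group of
the closed orientable surface of genus $m+1$.
\end{prop}

\begin{proof}
Identify the two paths of $X$ with the two boundary lines of the strip $\R\times[0,1]$, on which
$c$ acts by a translation. Regard the interval around each vertex $v$, between the midpoints of its
two edges, as a mirror, and let consecutive mirrors meet at angle $\pi/3$. This orbifold has
fundamental group $W$. Its quotient by $c$ is a closed $2$-orbifold with fundamental group
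$\Gamma$. The subgroup $G$ corresponds to a closed orientable surface glued from six annuli.
The mirrors and corners give $3m$ edges and $m$ vertices, so the Euler characteristic is $-2m$.
\end{proof}

\begin{prop}\label{prop:volume}
For the configuration of Proposition~\ref{prop:necklace} and all large $j$, the manifold $E_j$ is
obtained from $E$ by Dehn filling the two tori $T\times\{\pm1\}$ along the slope $j-\ii$. Moreover
$$
 \Vert N_j\Vert=\frac{6\vol(E_j)}{v_3}.
$$
In particular, $\Vert N_j\Vert$ takes infinitely many values.
\end{prop}

\begin{proof}
Let $K^j\subset Y_j$ be the image of the two polygonal lines through the centers of the balls
$B_v^j$. Each cell $C_v^j$ is a convex $3$-ball, which the polygonal line crosses in an unknotted
arc made of two radial segments. Consecutive cells meet in a disc, and all other pairs of cells are
disjoint. So the image in $Y_j$ of the union of the balls consists of two solid tori with core
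$K^j$, and $E_j$ is the exterior of $K^j$.

One period of each polygonal line converges to the corresponding part of $|X|$, and $F_j$
converges smoothly to the identity. Hence, under the embedding of Proposition~\ref{prop:filling},
the link $K^j$ is $C^1$-close to $K$ on every edge. For large $j$ it is therefore isotopic to $K$
in $T\times(-1,1)$. This proves the first assertion. By Section~\ref{ssec:links}, the manifold
$E_j$ is hyperbolic for large $j$, and $\vol(E_j)$ tends to $\vol(E)$ while staying strictly below
it.

The mirrors on the $i$'th boundary torus of $E_j$ are $m_i$ annuli separated by meridians, where
$m_1+m_2=m$. So a collar of this torus can be written as $S^1\times(S^1\times[0,1])$ in such a way
that each mirror is the product of the first factor with an arc of $S^1\times\{0\}$.
In the description of $N_j$ given by Proposition~\ref{prop:cc}, the six copies of this collar are
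glued to a manifold $S^1\times\Sigma_i$. Here $\Sigma_i$ is a connected orientable surface with six
boundary circles and Euler characteristic $-2m_i$. The rest of $N_j$ consists of six copies of
$E_j$. All these pieces have incompressible boundary, so the tori between them are incompressible
in $N_j$. The formula follows from the theorem of Gromov and Soma.
\end{proof}

\subsection{A configuration without splittings}

Take a circle in $T\times\R$ of class $1\in\Lambda$, and a Hopf link inside a small ball disjoint
from it. Join the circle to the two components of the link by two disjoint arcs. Let $\Theta$ be a
component of the preimage of the resulting graph in $\R^3$. It is a line with cycles attached to it
by arcs, and its stabilizer in $\Lambda$ is $\langle c\rangle$. Let $\alpha\subset\Theta$ be a lift
of the first component of the link. Its partner in the lifted Hopf link lies in $t^l\Theta$ for some
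$l$. By leading the second arc around $T$ a suitable number of times we arrange that $l=1$.
So $\Theta$ contains cycles $\alpha,\beta$ with
\begin{equation}\label{eq:link}
 \lk(\alpha,t\beta)=\pm1 .
\end{equation}
We isotope the graph into a grid and refine the grid by the factor $8$. With the refined mesh as the
unit of length, we set
$$
 V=(\Theta\cap\Z^3)+\{0,1\}^3 .
$$

\begin{prop}\label{prop:thick}
The standard balls centered at the points of $V$ form a periodic configuration. Its graph $X$ stays
connected when at most two vertices are removed, and $\alpha,\beta$ are induced cycles of $X$.
\end{prop}

\begin{proof}
Condition~\eqref{C1} and the assertion on $\alpha,\beta$ follow from Section~\ref{ssec:grid}.
For $l\neq0$ the graphs $\Theta$ and $t^l\Theta$ are at distance at least $8$ in the maximum norm,
which gives condition~\eqref{C2}. The translation $c$ has even length, so colouring by the parity of
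the sum of the co-ordinates gives condition~\eqref{C4}.

Choose an edge of the unrefined grid on the $c$-invariant line in $\Theta$. In suitable
co-ordinates it is $[0,8]\times\{(0,0)\}$, and near its middle $V$ coincides with the column
$\Z\times\{0,1\}^2$. Delete the four edges of $X$ between the levels $4$ and $5$ of this column,
together with their images under $\langle c\rangle$. The remaining graph falls into pieces that
$\langle c\rangle$ permutes simply transitively, and $\nu$ is defined by numbering these pieces.
As hinges we take the even endpoints of the deleted edges. They are pairwise non-adjacent.

Up to an isometry, a hinge is centered at $0$ and its neighbours at $e_1,-e_1,e_2,e_3$, where
$e_1,e_2,e_3$ is the standard basis. For these five points $p$, the vectors $(1,p,|p|^2-\frac13)$
are linearly independent. This gives condition~\eqref{C3}.

Finally, $V$ is covered by the cubes $p+\{0,1\}^3$ with $p\in\Theta\cap\Z^3$. The edge graph of a
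cube stays connected after removing two vertices. Cubes at consecutive points of $\Theta$ share four
vertices. As $\Theta$ is connected, so is $X$ with at most two vertices removed.
\end{proof}

The next argument follows the idea of the visual decompositions of Coxeter groups due to
M.~Mihalik and S.~Tschantz~\cite{MT}.

\begin{prop}\label{prop:rigid}
For the configuration of Proposition~\ref{prop:thick}, the group $G$ is hyperbolic and does not
split over a trivial or cyclic subgroup. The group $\Out(G)$ is finite.
\end{prop}

\begin{proof}
Let $\Gamma$ act without inversions on a tree, with virtually cyclic edge stabilizers. We show that
it fixes a vertex. Let $\mathcal T_v$ be the non-empty subtree fixed by $s_v$. If $u,v$ are
adjacent then $s_u,s_v$ generate a finite group, so $\mathcal T_u$ meets $\mathcal T_v$.

By~\eqref{eq:three}, an edge $\epsilon$ of the tree lies in $\mathcal T_v$ for at most two vertices
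$v$. The other vertices span a connected subgraph of $X$, so their subtrees all lie on the same side
of $\epsilon$. If two subtrees $\mathcal T_u,\mathcal T_v$ were disjoint, any edge of the shortest
path between them would violate this. So the subtrees intersect pairwise, and by Helly's property
any finitely many of them have a common vertex. For three of them this vertex is unique, again
by~\eqref{eq:three}. It is therefore the unique vertex fixed by $W$. Since $W$ is normal, it is
fixed by $\Gamma$.

The group $\Gamma$ is hyperbolic by Proposition~\ref{prop:cc}, and one-ended by Stallings' theorem.
It is not virtually a closed surface group, because it contains the hyperbolic polygon group
$W_\alpha$ with infinite index. B.~Bowditch~\cite{Bo1} proved that a group with these three
properties splits over a two-ended subgroup if and only if its boundary has a local cut point.
The finite index subgroup $G$ has the same three properties and the same boundary as $\Gamma$.
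So it does not split over a trivial or cyclic subgroup either. A torsion-free hyperbolic group
without such splittings has finite outer automorphism group, by the theorems of
F.~Paulin~\cite{Pa} and of M.~Bestvina and M.~Feighn~\cite{BF}.
\end{proof}

We set $A=G\cap W_\alpha$ and $B=G\cap W_\beta$. These are fundamental groups of closed orientable
hyperbolic surfaces, so Section~\ref{ssec:int} applies.

\begin{prop}\label{prop:intersection}
For the configuration of Proposition~\ref{prop:thick} and all large $j$ we have
$$
 I_{M_j}(c^j)=\pm1 .
$$
\end{prop}

\begin{proof}
Let $\alpha_j,\beta_j\subset\R^3$ be the closed polygons through the centers of the balls $B_v^j$
with $v\in\alpha$ and $v\in\beta$ respectively. Lift them vertically to $\partial P_j$.

Let $\Delta_\alpha\subset\Hy^2$ be a polygon with angles $\pi/3$ whose sides are labelled by the
vertices of $\alpha$. Map its boundary onto the lift of $\alpha_j$, sending each side into the face
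with the same label. By~\eqref{eq:epigraph} this map extends to $\Delta_\alpha$ so that the interior
goes to the interior of $P_j$. Extending further by reflections, we obtain a $W_\alpha$-equivariant
map $a\colon\Hy^2\to\Hy^4$. We construct $b$ from $\beta$ in the same way.

For large $j$ the cycles $\alpha$ and $\beta'=c^j\beta$ of $X$ are disjoint. So
$W_\alpha\cap W_{\beta'}$ is trivial, and $I_{M_j}(c^j)$ is the intersection number of $a$ and
$c_j^{\,j}b$. Both $a(\Delta_\alpha)$ and $c_j^{\,j}b(\Delta_\beta)$ lie in $P_j$, and their
boundary curves are disjoint. Suppose that $wx=w'x'$, where $w\in W_\alpha$, $w'\in W_{\beta'}$,
and $x,x'$ lie on these two discs. Then $x=x'$, since each $W$-orbit meets $P_j$ once. This point
is interior to $P_j$, so $w=w'$, and hence $w=w'=1$.

Thus only the two discs contribute. The map $(x,y)\mapsto(x,y-f(x))$ turns them into singular discs
in the upper half-space with boundaries $\alpha_j$ and $c_j^{\,j}\beta_j$. Their intersection
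number is therefore $\pm\lk(\alpha_j,c_j^{\,j}\beta_j)$. By~\eqref{eq:limits} these two polygons
converge to $\alpha$ and $t\beta$, and we conclude by~\eqref{eq:link}.
\end{proof}

\section{Linked subspaces in higher dimensions}\label{sec:high}

Let $n\geq5$, and let $H\subset\C\times\R^{n-3}$ be the hyperplane $h_1=0$. It is preserved by
$\Lambda$. Let $S_Q$ be the $(n-3)$-sphere in $H$ with center $0$ and radius $\frac14$. Fix an
irrational number $0<\varepsilon<\frac14$. Let $S_P$ be the circle that meets $H$ orthogonally at
the two points $(0,0)$ and $(\ii+\varepsilon,0)$.

The $\Lambda$-translates of $S_P$ and $S_Q$ are pairwise disjoint. Indeed, the translates of $S_P$
lie in distinct parallel planes, and they meet $H$ only at points whose distance from $\Lambda$ is
less than $\frac14$. Counting intersections with the flat discs bounded by $S_Q$ and $tS_Q$ we find
\begin{equation}\label{eq:link2}
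 \lk(S_P,S_Q)=\pm1,\qquad\lk(S_P,tS_Q)=\pm1 .
\end{equation}
In this section $P\cong\Hy^2$ and $Q\cong\Hy^{n-2}$ denote the totally geodesic subspaces bounded
by $S_P$ and $S_Q$. By~\eqref{eq:link2} they meet in one point $o$. We write $d$ for hyperbolic
distance, and $\mathcal S_j$ for the family of all subspaces $c_j^kP$ and $c_j^kQ$ with $k\in\Z$.

\begin{prop}\label{prop:projection}
There is $R>0$ with the following property for all large $j$. If $S$ is $P$ or $Q$, then the
nearest point projection to $S$ of any other member of $\mathcal S_j$ lies within distance $R$ of
$o$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:return} and the disjointness of the $\Lambda$-translates, there is
$\eta>0$ such that, for large $j$, the boundaries of all other members stay at Euclidean distance at
least $\eta$ from $\partial S$. The projection extends continuously to
$S^{n-1}\setminus\partial S$, so it maps these boundaries into a fixed ball of $S$ around $o$.
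This ball is an intersection of half-spaces of $S$, and the preimage of a half-space of $S$ is a
half-space of $\Hy^n$. So the preimage of the ball is convex, and it contains the subspaces
themselves.
\end{proof}

Orientation preserving torsion-free cocompact lattices exist in every dimension~\cite{Bor}, and they
are residually finite. So for any $D>0$ we can choose such lattices $A\subset\Isom(P)$ and
$B\subset\Isom(Q)$, all of whose non-trivial elements move $o$ by at least $D$. We extend their
actions to $\Hy^n$, trivially in the normal directions. Define
$$
 G=A*B*\langle c\rangle,\qquad\rho_j\colon G\to\Isom(\Hy^n)
$$
by these actions and by $\rho_j(c)=c_j$. The following is a uniform version of the combination
theorems of R.~Gitik~\cite{Gi} and of M.~Baker and D.~Cooper~\cite{BC}. We include the proof because
$D$ must not depend on $j$.

\begin{prop}\label{prop:combination}
If $D$ is large enough, then $\rho_j\in\CC(G,n)$ for all large $j$.
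\end{prop}

\begin{proof}
We use two standard estimates. First, there is a universal constant $C_0$ such that, if $x',y'$ are
the projections of $x,y$ to a totally geodesic subspace, and either $y=y'$ or $d(x',y')\geq1$, then
\begin{equation}\label{eq:proj}
 d(x,y)\geq d(x,x')+d(x',y')+d(y',y)-C_0 .
\end{equation}
Second, let $\delta$ be the constant in the four point inequality for Gromov products in $\Hy^n$.
Suppose that points $y_0,\ldots,y_{m+1}$ satisfy $(y_{i-1}|y_{i+1})_{y_i}\leq C$ and
$d(y_i,y_{i+1})>2C+2\delta$. Then $(y_0|y_{i+1})_{y_i}\leq C+\delta$ by induction on $i$, and hence
\begin{equation}\label{eq:chain}
 d(y_0,y_{m+1})\geq\sum_{i=0}^m d(y_i,y_{i+1})-2m(C+\delta).
\end{equation}
We take $C=2R+C_0$ and $D>8(C+\delta)+1$, and we omit $\rho_j$ from the notation.

Write an element of $G\setminus\langle c\rangle$ in normal form as
$$
 \gamma=c^{k_0}g_1c^{k_1}\cdots g_mc^{k_m}.
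$$
Here each $g_i$ is a non-trivial element of $A$ or $B$, and $k_i\neq0$ whenever $g_i$ and $g_{i+1}$
lie in the same factor. Let $S_i\in\{P,Q\}$ be the subspace that belongs to the factor of $g_i$.
Put $\gamma_i=c^{k_0}g_1\cdots g_{i-1}c^{k_{i-1}}$ and
$$
 Z_i=\gamma_iS_i,\qquad p_i=\gamma_io,\qquad q_i=\gamma_ig_io,\qquad D_i=d(p_i,q_i)\geq D .
$$
Let $y_i\in Z_i$ be the midpoint of $[p_i,q_i]$, and set $y_0=o$ and $y_{m+1}=\gamma o$.

By Proposition~\ref{prop:projection}, the projection to $Z_i$ sends $Z_{i-1}$ within distance $R$
of $p_i$, and $Z_{i+1}$ within distance $R$ of $q_i$. The same holds for the point $y_0$ when $i=1$,
and for $y_{m+1}$ when $i=m$, because $c^ko$ lies in both $c^kP$ and $c^kQ$. Now~\eqref{eq:proj}
and the triangle inequality give $(y_{i-1}|y_{i+1})_{y_i}\leq C$. For $1\leq i<m$,
applying~\eqref{eq:proj} to $Z_i$ and then to $Z_{i+1}$ gives
$$
 d(y_i,y_{i+1})\geq\frac{D_i}2+d(q_i,y_{i+1})-C
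 \geq\frac{D_i}2+d(o,c^{k_i}o)+\frac{D_{i+1}}2-2C .
$$
In the same way
$$
 d(y_0,y_1)\geq d(o,c^{k_0}o)+\frac{D_1}2-C,\qquad
 d(y_m,y_{m+1})\geq\frac{D_m}2+d(o,c^{k_m}o)-C .
$$
All these distances exceed $2C+2\delta$, so~\eqref{eq:chain} yields
$$
 d(o,\gamma o)\geq\sum_{i=1}^m(D_i-4C-2\delta)+\sum_{i=0}^md(o,c^{k_i}o)
 \geq\frac12\sum_{i=1}^md(o,g_io)+|\Re L_j|\sum_{i=0}^m|k_i| .
$$
The resulting lower bound also holds for powers of $c$. Since $A$ and $B$ are cocompact lattices
acting freely, it is at least a positive multiple of the word length of $\gamma$. So the orbit map
is a quasi-isometric embedding.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In each case we have a convergent sequence of representations $\rho_j$, lying in $\CC(G,n)$ for
large $j$, with orientable quotients $M_j=\Hy^n/\rho_j(G)$. By Section~\ref{ssec:cc}, all
assertions follow once we show that the $M_j$ represent infinitely many homeomorphism types.

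\subsection{Surface groups}

Let $g\geq2e+1$, and take the configuration of Proposition~\ref{prop:necklace} with $m=g-1$.
By Propositions~\ref{prop:cc} and~\ref{prop:surface}, the $M_j$ are convex cocompact and their
fundamental group is that of the closed orientable surface of genus $g$. Each $M_j$ is the interior
of a compact manifold with connected boundary $N_j$. By Proposition~\ref{prop:ends}, the number
$\Vert N_j\Vert$ depends only on the homeomorphism type of $M_j$. By Proposition~\ref{prop:volume}
it takes infinitely many values. This proves case~\eqref{main:surface}.

\subsection{A group without splittings}

Take the configuration of Proposition~\ref{prop:thick}. The group $G$ has the required properties by
Proposition~\ref{prop:rigid}. Suppose that infinitely many $M_j$ are homeomorphic to each other.
Since $\Out(G)$ is finite, there is an index $j_0$ such that infinitely many $M_j$ are homeomorphic
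to $M_{j_0}$ by maps that induce the trivial outer automorphism of $G$.
Proposition~\ref{prop:intersection} then gives $I_{M_{j_0}}(c^j)\neq0$ for infinitely many $j$.
The double cosets $Ac^jB$ are pairwise distinct, because $\varphi$ takes the value $j$ on $Ac^jB$.
This contradicts the finiteness of the support of $I_{M_{j_0}}$, and proves
case~\eqref{main:rigid}.

\subsection{Higher dimensions}

Take $G$ and $\rho_j$ from Proposition~\ref{prop:combination}. Let $\varphi\colon G\to\Z$ be the
homomorphism that kills $A$ and $B$ and sends $c$ to $1$. By~\eqref{eq:limits}
and~\eqref{eq:link2}, for large $j$ the plane $P$ meets each of $Q$ and $c_j^{\,j}Q$ transversely
in one point. Therefore
$$
 I_{M_j}(1)=\pm1,\qquad I_{M_j}(c^j)=\pm1 .
$$
Let $\omega_j$ be the difference between the largest and the smallest value of $\varphi$ on the
support of $I_{M_j}$. We have just seen that $j\leq\omega_j<\infty$.

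We claim that $\omega_j$ depends only on the homeomorphism type of $M_j$. The groups $A$ and $B$
are freely indecomposable and not cyclic. They are not isomorphic, since their cohomological
dimensions are $2$ and $n-2\geq3$. By the uniqueness of the Grushko decomposition, every
automorphism of $G$ sends each of them to a conjugate of itself. In particular it sends $\varphi$ to
$\pm\varphi$. Replacing $A$ and $B$ by conjugates translates the set of values of $\varphi$ on the
support of $I_{M_j}$, and changing orientations multiplies $I_{M_j}$ by a sign. None of these
operations changes $\omega_j$, which proves the claim. As $\omega_j\to\infty$,
case~\eqref{main:high} follows. \qed

\end{document}
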